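\documentclass[a4paper,12pt,twoside]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\ot}{\otimes}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\head}[1]{\vskip 3mm\noindent{\bf #1}\par\nopagebreak\vskip 1mm}

\title[Cartesian square roots of automorphisms and flows]{Cartesian square roots of ergodic automorphisms and flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct non-isomorphic mixing automorphisms with isomorphic Cartesian squares, which answers a question of Thouvenot. More generally, every countable commutative semigroup is realized by Cartesian products of mixing automorphisms, and also of weakly mixing area-preserving $C^\infty$ diffeomorphisms of the disc.
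\end{abstract}

\maketitle

\tableofcontents

\section*{\bf Introduction}

\head{Automorphisms and their products}

By an automorphism we mean an invertible measure-preserving map of a standard probability space, considered modulo null sets. We write $T\simeq S$ for measure-theoretic isomorphism, also when $T$ and $S$ are diffeomorphisms. The isomorphism classes form a commutative semigroup under the Cartesian product. This paper concerns the relations that can hold in that semigroup.

\head{Square roots}

J.-P.~Thouvenot asked whether
\begin{equation}\label{question}
T\times T\simeq S\times S\quad\text{implies}\quad T\simeq S,
\end{equation}
see \cite{RT}, \cite{Ku}, \cite{Ry}. If $T$ is Bernoulli, \eqref{question} follows from Ornstein's theory. It also holds when the powers of $T$ have suitable weak limits, as they do for a generic automorphism (Ryzhikov and Troitskaya \cite{RT}). For flows, Ku{\l}aga \cite{Ku} obtained positive results under $\alpha$-weak mixing or joining primeness, and Ryzhikov \cite{Ry} did so in the presence of a weak limit of integral form. We know of no earlier counterexample.

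In algebra the analogous implication often fails. For torsion-free Abelian groups this goes back to J\'onsson \cite{Jo} and Corner \cite{Co}. For countable Boolean algebras, Ketonen \cite{Ke} proved that direct products can model any countable commutative semigroup.

\head{Liftable symmetries}

Let $G_\varphi(\omega,\kappa)=(G\omega,\kappa+\varphi(\omega))$ and $G_\psi$ be two skew products with the same Abelian fibre group. Let $R$ commute with $G$, and let $v$ be an automorphism of the fibre group. The map $(\omega,\kappa)\mapsto(R\omega,v\kappa+g(\omega))$ conjugates $G_\varphi$ to $G_\psi$ exactly when
\begin{equation}\label{lifteq}
\psi\circ R-v\circ\varphi=g\circ G-g .
\end{equation}

Conze and Lema\'nczyk \cite{CL} studied this equation, with $\psi=\varphi$ and $v=Id$, for step functions over rotations. They found rigid special flows in which no symmetry outside the flow is a lift. To exclude solutions, they pass to well-chosen multiples of the denominators of the rotation. At these times the base is still close to the identity, while the ergodic sums have grown to order one.

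We borrow from \cite{CL} the language of liftable symmetries, and one of our two models uses a similar test. We choose the base so that $G\times G$ has symmetries that mix the two coordinates. One of them solves \eqref{lifteq} for the squares, whereas the size of the ergodic sums rules out a solution for the roots.

\head{An example}

Let $G$ be the shift on $\R^{\Z}$, with the law of the stationary Gaussian process whose spectral measure is the Riesz product \eqref{riesz} below. Let $\widehat\Q$ be the dual group of $\Q$, written additively for the moment, and define $\iota:\R\to\widehat\Q$ by $\iota(x)(r)=e^{irx}$. Put
$$T(\omega,\kappa)=(G\omega,\kappa+\iota(\omega_0)),\qquad S(\omega,\kappa)=(G\omega,\kappa+\iota(\sqrt2\,\omega_0)).$$
The map
$$\big((\omega,\kappa),(\omega',\kappa')\big)\longmapsto\Big(\big(\tfrac{\omega+\omega'}{\sqrt2},\kappa+\kappa'\big),\big(\tfrac{\omega-\omega'}{\sqrt2},\kappa-\kappa'\big)\Big)$$
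is invertible, preserves the measure, and conjugates $T\times T$ to $S\times S$. We will see that $T$ and $S$ are mixing, and that an isomorphism between them would force $\sqrt2$ to be rational.

\head{Main result}

\begin{thm}\label{main}
1) The implication \eqref{question} is false.

\noindent 1a) There are continuum many mixing automorphisms of zero entropy, none of which is a factor of another, whose Cartesian squares are all isomorphic.

\noindent 1b) There are continuum many weakly mixing automorphisms, no two of which are spectrally isomorphic, whose Cartesian squares are all isomorphic.

\noindent 1c) There is an infinite family as in 1b) made of area-preserving $C^\infty$ diffeomorphisms of the closed disc.

\vskip 1mm
\noindent 2) Let $(\Sigma,+)$ be a countable commutative semigroup. There are pairwise non-isomorphic automorphisms $T_s$, $s\in\Sigma$, such that
$$T_s\times T_t\simeq T_{s+t}\quad\text{for all }s,t\in\Sigma .$$
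2a) They can be chosen mixing and of zero entropy.

\noindent 2b) They can be chosen to be weakly mixing area-preserving $C^\infty$ diffeomorphisms of the closed disc.

\vskip 1mm
\noindent 3) In each case the automorphisms are time-one maps of measurable flows, and the stated isomorphisms hold for these flows.
\end{thm}

By 3), the question has a negative answer for flows as well. Here are some instances of 2), in which $T^{\times m}$ denotes the $m$-th Cartesian power.
\begin{itemize}
\item For $\Sigma=\Z/2\Z$ we get a mixing $T$ with $T\simeq T^{\times3}$ and $T\not\simeq T^{\times2}$.
\item For $\Sigma=\Z/n\Z$ we get $T,S$ such that $T^{\times m}\simeq S^{\times m}$ if and only if $n$ divides $m$.
\item For $\Sigma=\{1,\dots,n\}$ with the operation $\min(s+t,n)$ we get $T,S$ such that $T^{\times m}\simeq S^{\times m}$ if and only if $m\geq n$.
\end{itemize}
Ketonen's theorem is used only in part 2).

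Several ingredients have a history. Circle extensions by Gaussian cocycles were studied by Lema\'nczyk, Lesigne and Skrenty \cite{LLS}, and the last step of Theorem~\ref{class} in the mixing case is a form of their coboundary criterion. The description of isomorphisms of group extensions over a canonical factor is due to Newton \cite{Ne}. The smooth models come from the method of Anosov and Katok \cite{AK}; a Gaussian--Kronecker automorphism was realized in this way by Benhenda \cite{Be}.

Section~\ref{functor} attaches an automorphism $T^A$ to each countable subgroup $A$ of a Hilbert space, so that orthogonal sums become Cartesian products. Section~\ref{prelim} lists the results we quote. Section~\ref{models} gives two choices of the data on which $T^A$ depends. In Section~\ref{funeq} we show that $T^A$ determines $A$ up to isometry, and we prove 1a) and 1b). Part 2a) is proved in Section~\ref{semigroups}. Section~\ref{questions} contains some questions. The smooth statements 1c) and 2b) are proved in the Appendix.

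\section{\bf Extensions attached to a Euclidean group}\label{functor}

A {\em Euclidean group} is a non-zero countable subgroup $A$ of a real Hilbert space. We write $|a|$ for the norm and $V_A$ for the closed linear span of $A$. An {\em isometry} $v:B\to A$ is a group homomorphism with $|v(b)|=|b|$. By polarization it preserves inner products, so it extends to a linear isometry $V_B\to V_A$. We write $A\simeq B$ if there is a surjective isometry. The group $A\oplus B$ is taken inside the orthogonal sum $V_A\oplus V_B$.

Fix a separable real Hilbert space $H$. Let $\Omega_A$ be the Gaussian probability space over $H\ot V_A$. It carries a linear isometry $W:H\ot V_A\to L^2(\Omega_A)$ whose values are real centered Gaussian variables generating the $\sigma$-algebra. If $U$ is an orthogonal operator on $H$, we also write $U$ for $U\ot Id$. The Gaussian automorphism $G_U$ of $\Omega_A$ is defined by $W(h)\circ G_U=W(Uh)$.

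Let $\widehat A$ be the compact dual group, written multiplicatively and equipped with Haar measure. Put $X_A=\Omega_A\times\widehat A$. For $\xi\in H$ the formula
$$\varphi_\xi(\omega)(a)=\exp\big(iW(\xi\ot a)(\omega)\big)$$
defines a character of $A$ for a.e.\ $\omega$, since $A$ is countable. To an affine isometry $\gamma(h)=Uh+\xi$ of $H$ we associate the skew product
$$T^A_\gamma(\omega,\kappa)=\big(G_U\omega,\ \kappa\cdot\varphi_\xi(\omega)\big).$$

Set $\chi_a(\omega,\kappa)=\kappa(a)$ and $\cH_a=L^2(\Omega_A)\chi_a$. Then $L^2(X_A)=\bigoplus_{a\in A}\cH_a$, and each $\cH_a$ is invariant under $T^A_\gamma$. The functions
$$E(h,a)=e^{iW(h)}\chi_a,\qquad h\in H\ot V_A,$$
span a dense subspace of $\cH_a$. They satisfy
\begin{align}
\langle E(h,a),E(h',a)\rangle&=\exp\big(-\tfrac12\|h-h'\|^2\big),\label{gram}\\
E(h,a)\circ T^A_\gamma&=E(Uh+\xi\ot a,\,a).\label{action}
\end{align}

\begin{prop}\label{basic}
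a) We have $T^A_{\gamma\gamma'}=T^A_{\gamma'}\circ T^A_\gamma$. If $\gamma_n\to\gamma$ pointwise on $H$, then $T^A_{\gamma_n}\to T^A_\gamma$ in the weak topology.

b) There is an isomorphism $T^{A\oplus B}_\gamma\simeq T^A_\gamma\times T^B_\gamma$.

c) An isometry $v:B\to A$ induces a factor map from $T^A_\gamma$ onto $T^B_\gamma$. It is an isomorphism if $v$ is onto.

The maps in b) and c) do not depend on $\gamma$.
\end{prop}

\begin{proof}
a) Both claims follow from \eqref{gram} and \eqref{action}.

b) The space $H\ot V_{A\oplus B}$ is the orthogonal sum of $H\ot V_A$ and $H\ot V_B$, and orthogonal Gaussian subspaces are independent. Hence $\Omega_{A\oplus B}=\Omega_A\times\Omega_B$. The dual of $A\oplus B$ is $\widehat A\times\widehat B$, and the cocycles split accordingly.

c) The linear isometry $Id\ot v$ induces a measure-preserving map $\Omega_A\to\Omega_B$. The dual of the injective homomorphism $v$ maps $\widehat A$ onto $\widehat B$ and preserves Haar measure. The product of these two maps pulls $E(h,b)$ back to $E((Id\ot v)h,v(b))$, so it is equivariant by \eqref{action}. Both maps are invertible when $v$ is onto.
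\end{proof}

An {\em affine flow} is a continuous one-parameter group $\gamma_t(h)=U_th+c(t)$ of affine isometries of $H$. By a) and Mackey's theorem \cite{Ma}, $(T^A_{\gamma_t})_{t\in\R}$ is realized by a measurable flow. Once an affine flow is fixed, we put
$$T^A=T^A_{\gamma_1},\qquad G=G_{U_1}.$$
All isomorphisms of products in Theorem~\ref{main} will come from b) and c), so part 3) needs no separate proof.

The $n$-th ergodic sum of the Gaussian cocycle $W(c(1)\ot a)$ is $W(c(n)\ot a)$. By \eqref{gram} and \eqref{action},
\begin{equation}\label{corr}
\langle E(h,a)\circ (T^A)^n,E(h',a)\rangle=\exp\big(-\tfrac12\|U_nh-h'+c(n)\ot a\|^2\big).
\end{equation}

\section{\bf Preliminaries}\label{prelim}

We write $\ee(x)=e^{2\pi ix}$ and $\T=\R/\Z$.

\head{Reminders on Gaussian automorphisms}

The space $L^2(\Omega_A)$ is the orthogonal sum of the Wiener chaoses, which are $G_U$-invariant; see \cite{CFS}, \cite{Ja}. The chaos of order $0$ consists of the constants. The first chaos consists of the functions $W(h)+iW(h')$.

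Let $\sigma$ be a measure of maximal spectral type of the complexification of $U$. The spectral measures of functions in the $m$-th chaos are absolutely continuous with respect to $\sigma^{*m}$. In particular $G_U$ is weakly mixing if $\sigma$ is continuous. If $\sigma$ is singular, then $G_U$ has zero entropy \cite{dlR}. A compact group extension has the same entropy as its base.

\head{Reminders on Riesz products}

Consider the symmetric probability measure on $\T$ given by
\begin{equation}\label{riesz}
\sigma=\prod_{j\geq1}\Big(1+\frac{\cos(2\pi4^j\theta)}{\sqrt j}\Big)\,d\theta .
\end{equation}
If $n=\sum_j\epsilon_j4^j$ with $\epsilon_j\in\{-1,0,1\}$, then $\widehat\sigma(n)=\prod_{\epsilon_j\neq0}(2\sqrt j)^{-1}$. All other Fourier coefficients vanish. Since $\sum_j1/j=\infty$, the measure $\sigma$ is singular \cite[Ch.~V, \S7]{Zy}. On the other hand,
$$\sum_{n\in\Z}\widehat\sigma(n)^4=\prod_{j\geq1}\Big(1+\frac1{8j^2}\Big)<\infty .$$
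Thus $\widehat\sigma(n)\geq0$, $\widehat\sigma(n)\to0$, and $\sigma*\sigma$ is absolutely continuous. In particular $\sigma$ has no atoms.

\head{Reminders on Boolean algebras}

Ketonen \cite{Ke} proved that every countable commutative semigroup embeds in the semigroup of isomorphism types of countable Boolean algebras under direct product. By Stone duality this reads as follows.

\begin{thm}[Ketonen]\label{ketonen}
For every countable commutative semigroup $\Sigma$ there are pairwise non-homeomorphic, non-empty, compact, metrizable, zero-dimensional spaces $K_s$, $s\in\Sigma$, such that the disjoint union $K_s\sqcup K_t$ is homeomorphic to $K_{s+t}$ for all $s,t$.
\end{thm}

To make sure that no $K_s$ is empty, adjoin a new neutral element to $\Sigma$ before embedding it. Only that element can correspond to the empty space.

\section{\bf Two affine flows and their ergodic sums}\label{models}

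\subsection{\bf Model (M): a mixing base}

\

View the measure \eqref{riesz} as a measure on $[-\frac12,\frac12]$. Put
$$H=\{h\in L^2(\sigma):\ h(-\theta)=\overline{h(\theta)}\},\qquad U_th=\ee(t\theta)h,\qquad c(t)=\frac{\ee(t\theta)-1}{\ee(\theta)-1}.$$
We have $|c(t)|\leq\pi|t|/2$ and $c(s+t)=c(s)+U_sc(t)$, so this is an affine flow. The complexification of $H$ is $L^2(\sigma)$. Since $\widehat\sigma\geq0$,
\begin{equation}\label{growth}
\|c(-n)\|^2=\|c(n)\|^2=\sum_{0\leq l,l'<n}\widehat\sigma(l-l')\geq n\qquad(n\geq1).
\end{equation}
The automorphisms $T$ and $S$ of the Introduction are $T^{\Q}$ and $T^{\sqrt2\,\Q}$ in this model.

\begin{prop}\label{propM}
In model (M), $T^A$ is mixing and has zero entropy. A function in $L^2(X_A)$ has a continuous singular spectral measure if and only if it belongs to the first chaos of $\Omega_A$.
\end{prop}

\begin{proof}
Let $a\neq0$. By \eqref{growth},
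$$\|U_nh-h+c(n)\ot a\|\geq|a|\sqrt{|n|}-2\|h\| .$$
Hence, by \eqref{corr}, the correlations of $E(h,a)$ are summable. These functions span $\cH_a$, so the spectrum on $\cH_a$ is absolutely continuous. The same is true on the chaoses of order at least $2$ in $\cH_0$, because $\sigma*\sigma$ is absolutely continuous.

What remains of $L^2(X_A)$ is the constants and the first chaos, and the latter has spectral type $\sigma$. This proves the second claim. Mixing follows from $\widehat\sigma(n)\to0$ and the Riemann--Lebesgue lemma. The entropy vanishes because $\sigma$ is singular.
\end{proof}

\subsection{\bf Model (R): a rigid base}

\

Let $(q_k)_{k\geq0}$ be any sequence of positive integers such that
\begin{equation}\label{qk}
q_0=1\quad\text{and}\quad 4q_k^2\ \text{ divides }\ q_{k+1}.
\end{equation}
Put $\delta_k=q_{k-1}/q_k$. Then $\delta_1\leq\frac14$ and
\begin{equation}\label{delta}
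\delta_{k+1}\leq\frac1{4q_k}\leq\frac{\delta_k}4\qquad(k\geq1).
\end{equation}

Let $Y$ be the disjoint union of blocks $Y_j$, $j=0,2,4,\dots$. Each block is a copy of the space of $0$--$1$ sequences $(x_i)$ indexed by the odd integers $i>j$, with the $(\frac12,\frac12)$ Bernoulli measure. Call $\rho$ the resulting infinite measure on $Y$. Define digits $d_i:Y\to\{0,1\}$, $i\geq0$, as follows: on $Y_j$,
$$d_j=1,\qquad d_i=x_i\ \text{ for odd }i>j,\qquad d_i=0\ \text{ otherwise}.$$
For even $k$, the function $d_k$ is the indicator of $Y_k$. Put
$$N_k=\sum_{i<k}d_iq_i\quad(k\geq1),\qquad\theta=\sum_{k\geq1}\frac{N_k}{q_k}.$$
We have $0\leq N_k\leq2q_{k-1}$, and $N_k$ vanishes on the blocks $Y_j$ with $j\geq k$. Hence
\begin{equation}\label{Nk}
\|N_k/q_k\|_{L^2(\rho)}\leq2\delta_k\sqrt k,
\end{equation}
and the series for $\theta$ converges pointwise and in $L^2(\rho)$.

Let $H$ be the complex space $L^2(\rho)$, regarded as a real Hilbert space. The affine flow of model (R) is
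$$U_th=\ee(t\theta)h,\qquad c(t)=\ee(t\theta)-1 .$$
We test it at the times
$$n_k=\frac{q_{k+1}}{2q_k},\qquad k\geq2\ \text{ even},$$
which are multiples of $q_k$. They play the part of the multiples of denominators in \cite{CL}.

\begin{lem}\label{lemR}
a) The complexification of $U_1$ has no eigenvalues.

b) As $k\to\infty$ through even values, $U_{n_k}\to Id$ strongly, $c(n_k)\to0$ weakly, and $\|c(n_k)\|\to2$.
\end{lem}

\begin{proof}
a) We have $\theta=\sum_id_i\tau_i$, where
$$\tau_i=q_i\sum_{k>i}\frac1{q_k}\in\big[\delta_{i+1},\tfrac43\delta_{i+1}\big].$$
By \eqref{delta}, $\sum_{l>i}\tau_l\leq\frac49\delta_{i+1}<\tau_i$ and $0\leq\theta<\frac12$. So $\ee(\theta)$ determines all the digits, and its level sets are null.

b) For $l\leq k$, $q_l$ divides $n_k$. Moreover $n_kN_{k+1}/q_{k+1}=d_k/2+N_k/(2q_k)$. Therefore
$$n_k\theta\equiv\frac{d_k}2+\varepsilon_k\pmod1,\qquad\varepsilon_k=\frac{N_k}{2q_k}+n_k\sum_{l\geq k+2}\frac{N_l}{q_l}.$$
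By \eqref{delta}, $n_k\delta_{k+2}\leq1/(8q_k)\leq\delta_k$. Together with \eqref{Nk} and \eqref{delta}, this gives $\|\varepsilon_k\|={\rm O}(\delta_k\sqrt k)\to0$. It follows that
$$\|c(n_k)+2d_k\|\leq2\pi\|\varepsilon_k\|\to0 .$$
The functions $d_k$, $k$ even, are orthonormal, which proves the two claims about $c(n_k)$.

If $h$ is bounded and supported on finitely many blocks, then $d_kh=0$ for large even $k$. So $\|U_{n_k}h-h\|=\|c(n_k)h\|\to0$. Such functions are dense in $H$.
\end{proof}

\begin{prop}\label{propR}
In model (R), the Koopman operators of $(T^A)^{n_k}$ converge weakly to the operator $P_A$ which acts on each $\cH_a$ as multiplication by $e^{-2|a|^2}$. The automorphism $T^A$ is weakly mixing.
\end{prop}

\begin{proof}
By Lemma~\ref{lemR} b),
$$\|U_{n_k}h-h'+c(n_k)\ot a\|^2\to\|h-h'\|^2+4|a|^2 .$$
The first claim now follows from \eqref{corr} and \eqref{gram}. If $a\neq0$, then $e^{-2|a|^2}<1$, so $\cH_a$ contains no eigenfunction. The base $G$ is weakly mixing by Lemma~\ref{lemR} a).
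\end{proof}

\section{\bf Functional equation, proof of parts 1a), 1b) of Theorem~\ref{main}}\label{funeq}

\begin{thm}\label{class}
Fix model (M) or model (R), and let $A,B$ be Euclidean groups.

a) $T^B$ is a factor of $T^A$ if and only if there is an isometry $B\to A$.

b) $T^A\simeq T^B$ if and only if $A\simeq B$.

c) In model (R), if $T^A$ and $T^B$ are spectrally isomorphic, then
$$\{|a|:a\in A\}=\{|b|:b\in B\}.$$
\end{thm}

\begin{proof}
A unitary equivalence of the Koopman operators conjugates $P_A$ to $P_B$. Comparing their eigenvalues gives c). The ``if'' parts of a) and b) are Proposition~\ref{basic} c).

Let $\Phi:X_A\to X_B$ be a factor map and put $JF=F\circ\Phi$. The operator $J$ is isometric and multiplicative, and it intertwines the Koopman operators.

\vskip 2mm
{\it Step 1: $J$ maps $L^2(\Omega_B)$ into $L^2(\Omega_A)$.}

In model (R) we have $JP_B=P_AJ$, and the fixed spaces of $P_B$ and $P_A$ are $L^2(\Omega_B)$ and $L^2(\Omega_A)$.

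In model (M), we use that $J$ preserves spectral measures and maps real functions to real functions. By Proposition~\ref{propM} there is a linear isometry $L:H\ot V_B\to H\ot V_A$ such that
\begin{equation}\label{linear}
W(h)\circ\Phi=W(Lh).
\end{equation}
The variables $W(h)$ generate the $\sigma$-algebra of $\Omega_B$, so the claim follows.

\vskip 2mm
{\it Step 2: there is a homomorphism $v:B\to A$ with $J\cH_b\subset\cH_{v(b)}$.}

Let $F=J\chi_b$. Then $|F|=1$ and $F\circ T^A=mF$, where $m=J\big(e^{iW(c(1)\ot b)}\big)$. By Step~1, $m$ is a function on $\Omega_A$. Each space $\cH_a$ is invariant under $T^A$ and under multiplication by $m$. So the component $F_a$ of $F$ in $\cH_a$ also satisfies $F_a\circ T^A=mF_a$.

The function $F_a\overline F$ is then invariant, hence constant by ergodicity. Thus each $F_a$ is a scalar multiple of $F$, and $F$ lies in a single space $\cH_{v(b)}$. The identity $\chi_{b+b'}=\chi_b\chi_{b'}$ shows that $v$ is additive. Step~1 gives $J\cH_b\subset\cH_{v(b)}$.

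If $\Phi$ is an isomorphism, then $J$ is onto, and so $v$ is onto.

\vskip 2mm
{\it Step 3: $|v(b)|=|b|$.}

Put $a=v(b)$. In model (R), $J\chi_b\in\cH_a$ is an eigenvector of $P_A$ with eigenvalue $e^{-2|b|^2}$. Hence $|a|=|b|$.

In model (M), write $J\chi_b=g\chi_a$, where $g$ is a function of modulus one on $\Omega_A$. We compute $(J\chi_b)\circ(T^A)^n$ in two ways, using \eqref{action} and \eqref{linear}. The result is the iterated form of \eqref{lifteq}:
\begin{equation}\label{cob}
e^{iW(\zeta_n)}\,g\circ G^n=g,\qquad\text{where }\ \zeta_n=c(n)\ot a-L\big(c(n)\ot b\big).
\end{equation}
Suppose that $|a|\neq|b|$. By \eqref{growth},
$$\|\zeta_n\|\geq\big||a|-|b|\big|\,\|c(n)\|\to\infty .$$
Consider the unitary operators $M_nf=e^{iW(\zeta_n)}f\circ G^n$ on $L^2(\Omega_A)$. For all $h,h'$,
$$\langle M_ne^{iW(h)},e^{iW(h')}\rangle=\exp\big(-\tfrac12\|\zeta_n+U_nh-h'\|^2\big)\to0 .$$
So $M_n\to0$ weakly. But \eqref{cob} says that $M_ng=g$ for all $n$, a contradiction.
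\end{proof}

\head{Proof of parts 1a) and 1b)}

The orthogonal map
$$(r,r')\longmapsto\Big(\frac{r+r'}{\sqrt2},\frac{r-r'}{\sqrt2}\Big)$$
sends $\Q\oplus\Q$ onto $\sqrt2\,\Q\oplus\sqrt2\,\Q$.

Choose positive numbers $\lambda_j$, $j\in\N$, that are linearly independent over $\Q$. For $\epsilon\in\{1,2\}^{\N}$, let $A_\epsilon\subset\ell^2(\N)$ be the group of finitely supported sequences whose $j$-th term lies in $\sqrt{\epsilon_j\lambda_j}\,\Q$. Applying the map above in each coordinate where it is needed, we see that all the groups $A_\epsilon\oplus A_\epsilon$ are isometric. By Proposition~\ref{basic}, all the squares $T^{A_\epsilon}\times T^{A_\epsilon}$ are isomorphic.

The squared norms of the elements of $A_\epsilon$ are the finite sums $\sum_j\epsilon_j\lambda_jr_j^2$ with $r_j\in\Q$. Suppose that $\epsilon_j\neq\epsilon'_j$. Then $\epsilon_j\lambda_j$ is a squared norm in $A_\epsilon$. It is not one in $A_{\epsilon'}$, because linear independence would give $\epsilon_j=\epsilon'_jr^2$ with $r\in\Q$. So the two sets of norms differ, and there is no isometry $A_\epsilon\to A_{\epsilon'}$.

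In model (M), Theorem~\ref{class} a) and Proposition~\ref{propM} give 1a). In model (R), Theorem~\ref{class} c) and Proposition~\ref{propR} give 1b). \qed

\section{\bf Orthogonal summands, proof of part 2a) of Theorem~\ref{main}}\label{semigroups}

By Theorem~\ref{class} b) and Propositions~\ref{basic} and~\ref{propM}, part 2a) is a consequence of the following statement.

\begin{prop}\label{alg}
For every countable commutative semigroup $\Sigma$ there are pairwise non-isometric Euclidean groups $A_s$, $s\in\Sigma$, such that $A_s\oplus A_t\simeq A_{s+t}$.
\end{prop}

We will encode the spaces $K_s$ of Theorem~\ref{ketonen} in such a way that their clopen subsets become the orthogonal summands of $A_s$.

\head{Construction of the groups}

Let $\cK$ be the topological sum of the spaces $K_s^i=K_s\times\{i\}$, where $s\in\Sigma$ and $i\in\{0,1,2\}$. It has countably many compact open subsets. Consider the natural homeomorphisms $K_s^0\to K_s^1$ and $K_s^0\to K_s^2$. For each pair $(s,t)$, choose also a homeomorphism $K_s^1\cup K_t^2\to K_{s+t}^0$. Each of these maps joins two disjoint compact open sets, so it extends to an involutive homeomorphism of $\cK$. Let $\Gamma$ be the countable group generated by these involutions.

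Choose a countable dense $\Gamma$-invariant set $D\subset\cK$ and put $Q=D\times\Gamma$. The action $g(z,g')=(gz,gg')$ of $\Gamma$ on $Q$ is free. In the real space $\ell^2(Q)$, let $(u_p)_{p\in Q}$ be the standard basis and put $\pi(g)u_p=u_{gp}$. For a compact open set $C\subset\cK$, let $Q_C=(C\cap D)\times\Gamma$, and let $\Pi_C$ be the orthogonal projection onto $\ell^2(Q_C)$. Then $\pi(g)\Pi_C=\Pi_{gC}\pi(g)$.

Let $\mathcal L$ be the countable additive group generated by the operators $\Pi_C\pi(g)$. Its elements are finite sums
$$L=\sum_gm_g\,\pi(g).$$
Here each $m_g:\cK\to\Z$ is locally constant with compact support, and it acts by multiplication through the first coordinate of $Q$. Let $\Z^{(Q)}$ be the group of finitely supported integer vectors.

\begin{lem}\label{generic}
There is $w\in\ell^2(Q)$ with the following properties.

(i) The numbers $1$ and $w(p)$, $p\in Q$, are linearly independent over $\Q$.

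(ii) If $n\in\Z^{(Q)}$, $L\in\mathcal L\setminus\{0\}$ and $p\in Q$, then $\|n+Lw\|^2\neq\langle n+Lw,u_p\rangle$.
\end{lem}

\begin{proof}
There are countably many equalities to avoid. Each is the vanishing of a continuous polynomial in $w$ of degree at most two. None of these polynomials is identically zero; in (ii) the quadratic part is $\|Lw\|^2$. Their zero sets are therefore closed and nowhere dense, and Baire's theorem applies.
\end{proof}

Fix such a $w$ and put
$$A=\Z^{(Q)}+\mathcal Lw,\qquad A(C)=\Pi_CA .$$
The countable group $A$ is invariant under all the operators $\pi(g)$ and $\Pi_C$. Hence $A(C)\subset A$ and $A(gC)=\pi(g)A(C)$. For disjoint $C$ and $C'$, the group $A(C\cup C')$ is the orthogonal sum of $A(C)$ and $A(C')$. Setting $A_s=A(K_s^0)$, we obtain
$$A_s\oplus A_t\simeq A(K_s^1)\oplus A(K_t^2)\simeq A(K_s^1\cup K_t^2)\simeq A_{s+t}.$$

\head{Recovering the space from the group}

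A subgroup $B$ of $A(C)$ is an {\em orthogonal summand} if $A(C)=B+B'$ for some subgroup $B'$ orthogonal to $B$. The zero subgroup is allowed.

\begin{lem}\label{summands}
The orthogonal summands of $A(C)$ are exactly the groups $A(C')$, where $C'\subset C$ is compact and open.
\end{lem}

\begin{proof}
We have seen that these groups are orthogonal summands. Conversely, let $B$ be an orthogonal summand, and let $\Pi$ be the orthogonal projection onto its closed linear span. Then $\Pi A(C)=B\subset A$.

For $p\in Q_C$, the vector $a=\Pi u_p$ lies in $A$ and satisfies $\|a\|^2=\langle a,u_p\rangle$. Write $a=n+Lw$. By Lemma~\ref{generic} (ii), $L=0$. So $a$ is an integer vector with $\sum_{p'}a(p')^2=a(p)$, which means that $a=0$ or $a=u_p$. Since $\Pi$ vanishes on the orthogonal complement of $\ell^2(Q_C)$, it is multiplication by the indicator of a set $I\subset Q_C$.

Now apply $\Pi$ to $\Pi_Cw\in A(C)$. We get $1_Iw=n+\sum_gm_g\pi(g)w$ for some $n$ and $(m_g)$. At a point $p=(z,g')$ of $Q$ this reads
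$$1_I(p)\,w(p)=n(p)+\sum_gm_g(z)\,w(g^{-1}p).$$
The points $g^{-1}p$ are distinct, because the action is free. By Lemma~\ref{generic} (i), $1_I(p)=m_{id}(z)$.

Since $D$ is dense, $m_{id}$ is the indicator of a compact open set $C'\subset C$. Then $I=Q_{C'}$, so $\Pi=\Pi_{C'}$ and $B=A(C')$.
\end{proof}

\begin{proof}[End of the proof of Proposition~\ref{alg}]
We have $u_p\in A(C')$ if and only if $p\in Q_{C'}$. As $D$ is dense, $A(C')\subset A(C'')$ holds if and only if $C'\subset C''$. By Lemma~\ref{summands}, the orthogonal summands of $A_s$, ordered by inclusion, form a copy of the Boolean algebra of clopen subsets of $K_s$.

A surjective isometry preserves orthogonal summands and their inclusions. So $A_s\simeq A_t$ implies, by Stone duality, that $K_s$ and $K_t$ are homeomorphic. Hence $s=t$.
\end{proof}

\section{\bf Questions}\label{questions}

\noindent{\bf Question 1.} Can two non-isomorphic $K$-automorphisms have isomorphic Cartesian squares?

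\vskip 2mm
\noindent{\bf Question 2.} Does \eqref{question} hold whenever $T$ has rank one, or whenever $T$ is weakly mixing with simple spectrum? Our examples never have simple spectrum, since the isometry $a\mapsto-a$ induces a symmetry that exchanges $\cH_a$ and $\cH_{-a}$.

\vskip 2mm
\noindent{\bf Question 3.} Which uncountable commutative semigroups can be realized as in part 2) of Theorem~\ref{main}?

\section{\bf Appendix. Smooth models, proof of parts 1c), 2b) of Theorem~\ref{main}}

Let $\D$ be the closed disc with normalized area, and let $(R_t)_{t\in\T}$ be its group of rotations.

\begin{prop}\label{smooth}
Let $A_1,A_2,\dots$ be Euclidean groups. The sequence $(q_k)$ of model (R) can be chosen so that every $T^{A_i}$ is isomorphic to an area-preserving $C^\infty$ diffeomorphism of $\D$.
\end{prop}

Applied to countably many of the groups $A_\epsilon$, this gives 1c). Applied to the groups of Proposition~\ref{alg}, and combined with Theorem~\ref{class} b) and Proposition~\ref{propR}, it gives 2b).

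\subsection{\bf Approximation by circle actions}

\

For $k\geq1$ and $t\in\T$, put
$$\gamma^{(k)}_t(h)=\ee(tN_k)h+\ee(tN_k)-1 .$$
The function $N_k$ is bounded, integer-valued and supported on finitely many blocks. So $\gamma^{(k)}$ is a continuous action of $\T$ by affine isometries of $H$. It depends only on $q_0,\dots,q_{k-1}$. The spaces $H$ and $X_A$ do not depend on the sequence $(q_k)$ at all.

Let $R^{(k)}_t=T^A_{\gamma^{(k)}_t}$ and $\alpha_k=\sum_{l=1}^k1/q_l$. Since $N_{k+1}\equiv N_k\pmod{q_k}$, we have
\begin{equation}\label{agree}
R^{(k+1)}_{1/q_k}=R^{(k)}_{1/q_k}.
\end{equation}
Similarly, $N_k\equiv N_l\pmod{q_l}$ for $l\leq k$, so $N_k\alpha_k\equiv\sum_{l\leq k}N_l/q_l\pmod1$. This sum converges to $\theta$ pointwise and in $L^2(\rho)$. Hence $\gamma^{(k)}_{\alpha_k}\to\gamma_1$ pointwise on $H$, and Proposition~\ref{basic} a) gives
\begin{equation}\label{limit}
R^{(k)}_{\alpha_k}\to T^A\quad\text{weakly}.
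\end{equation}

\begin{lem}\label{circle}
For each $k\geq1$ there is an isomorphism $J_k:X_A\to\D$ such that $J_kR^{(k)}_t=R_tJ_k$ for all $t\in\T$.
\end{lem}

\begin{proof}
The set $\{N_k=1\}\subset Y_0$ has positive measure. Let $f$ be its indicator, take $a\in A\setminus\{0\}$, and put
$$Z=W(f\ot a)-iW((if)\ot a).$$
This is a non-degenerate complex Gaussian variable, and $Z\circ R^{(k)}_t=\ee(t)Z$. Let $u=Z/|Z|$, and let $\mathcal I$ be the $\sigma$-algebra of $R^{(k)}$-invariant sets.

If $F$ is bounded and invariant and $m\neq0$, then $\int Fu^m=0$. So $u$ is uniformly distributed and independent of $\mathcal I$. Every eigenfunction of the circle action is a power of $u$ times an invariant function, so $u$ and $\mathcal I$ together generate the whole $\sigma$-algebra. Finally, $\mathcal I$ is non-atomic, because $|Z|$ is invariant.

Thus $R^{(k)}$ is isomorphic to the action on $[0,1]\times\T$ by rotations of the second coordinate. So is $(R_t)$.
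\end{proof}

\subsection{\bf Smooth conjugacies}

\

We use the following standard fact. The compactly supported area-preserving $C^\infty$ diffeomorphisms of an open rectangle are weakly dense in its group of automorphisms. Indeed, the permutations of the cells of fine grids are weakly dense \cite{Ha}, and each of them is a weak limit of such diffeomorphisms \cite{AK}; see also \cite{FW}.

\begin{lem}\label{dense}
Every automorphism of $\D$ that commutes with $R_{1/q}$ is a weak limit of area-preserving $C^\infty$ diffeomorphisms that commute with $R_{1/q}$.
\end{lem}

\begin{proof}
These weak limits form a closed group $\mathcal G$. Identify $\D$ with $\D_0\times\Z/q\Z$, where $\D_0$ is an open sector. In the coordinates (squared radius, angle), $\D_0$ is a rectangle. An automorphism commuting with $R_{1/q}$ has the form $(x,i)\mapsto(g_0x,i+m(x))$, where $g_0$ is an automorphism of $\D_0$ and $m:\D_0\to\Z/q\Z$ is measurable.

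By the fact just recalled, $\mathcal G$ contains all the maps $g_0\times Id$. After conjugation by one of them, the map $(x,i)\mapsto(x,i+m(x))$ becomes a rotation through an angle that is a step function of the radius. Replacing this step function by smooth functions that vanish near the centre shows that this map also belongs to $\mathcal G$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{smooth}]
We first treat a single group $A$. Fix a complete metric for the weak topology on the set of isomorphisms $X_A\to\D$, and a complete metric on ${\rm Diff}^\infty(\D)$. We construct inductively the integers $q_k$ and area-preserving diffeomorphisms $\Psi_k$, starting with $q_1=4$ and $\Psi_1=Id$. Put
$$\Phi_k=\Psi_kJ_k,\qquad S_k=\Psi_kR_{\alpha_k}\Psi_k^{-1}=\Phi_kR^{(k)}_{\alpha_k}\Phi_k^{-1}.$$

Suppose that $q_0,\dots,q_k$, $J_k$ and $\Psi_k$ have been chosen. Then $R^{(k+1)}$ is determined, and we take $J_{k+1}$ from Lemma~\ref{circle}. By \eqref{agree}, $J_kJ_{k+1}^{-1}$ commutes with $R_{1/q_k}$. Lemma~\ref{dense} provides an area-preserving diffeomorphism $\psi_k$ that commutes with $R_{1/q_k}$ and is as close as we wish to $J_kJ_{k+1}^{-1}$. Put $\Psi_{k+1}=\Psi_k\psi_k$. We choose $\psi_k$ so that $\Phi_{k+1}=\Psi_k\psi_kJ_{k+1}$ is within $2^{-k}$ of $\Phi_k$.

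Since $q_k\alpha_k\in\Z$, we have $S_k=\Psi_{k+1}R_{\alpha_k}\Psi_{k+1}^{-1}$. As $\alpha_{k+1}=\alpha_k+1/q_{k+1}$, we can now choose $q_{k+1}$ satisfying \eqref{qk} and so large that $S_{k+1}$ is within $2^{-k}$ of $S_k$ in ${\rm Diff}^\infty(\D)$.

The maps $\Phi_k$ converge to an isomorphism $\Phi$, and the maps $S_k$ converge to an area-preserving $C^\infty$ diffeomorphism $S$. By \eqref{limit}, $S=\Phi\,T^A\,\Phi^{-1}$.

For a sequence of groups, begin the construction for $A_i$ at stage $k=i$, with $\Psi_i=Id$. Each $q_{k+1}$ is then subject to \eqref{qk} and to finitely many lower bounds, so one sequence $(q_k)$ serves all the groups.
\end{proof}

\end{document}
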